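# Virtual braid groups are linear, and pure virtual braid groups are residually torsion-free nilpotent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pure virtual braid group $PV_n$ is residually torsion-free nilpotent for every $n$. This was known only for $n\le 3$. We also prove that the virtual braid group $VB_n$ has a faithful finite-dimensional real representation. It follows that $VB_n$ is residually finite, that it is residually soluble exactly when $n\le4$, and that finite type invariants separate pure virtual braids.

## 1. Introduction

Guaschi and Pereiro [GP] study when surface braid groups are residually nilpotent or residually soluble. For the Klein bottle the answers are $n\le2$ and $n\le4$. The question behind such results is whether the lower central series of the pure braid group separates braids. The answer is yes for the disc [FR], for orientable surfaces of positive genus [BGG, BB1], for non-orientable surfaces [BG, GP], and for welded braids [BerP]. A second motive for computing these series is the search for faithful linear representations [BGoG], which exist for the disc by Bigelow and Krammer [Big, Kra].

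Among the families treated by Darné, Palmer and Soulié [DPS], the case in which separation remains open is that of virtual braids. These are braids in thickened surfaces of arbitrary genus, up to stabilisation [Cis]. We settle both separation and linearity for them.

The virtual braid group splits in two ways, $VB_n=PV_n\rtimes\mathfrak S_n=KB_n\rtimes\mathfrak S_n$. By [Bar, BB2], with $i,j,k,l$ distinct elements of $\{1,\dots,n\}$,

$$PV_n=\langle\lambda_{ij}\mid\lambda_{ij}\lambda_{ik}\lambda_{jk}=\lambda_{jk}\lambda_{ik}\lambda_{ij},\ \ \lambda_{ij}\lambda_{kl}=\lambda_{kl}\lambda_{ij}\rangle,$$

$$KB_n=\langle\delta_{ij}\mid\delta_{ij}\delta_{jk}\delta_{ij}=\delta_{jk}\delta_{ij}\delta_{jk},\ \ \delta_{ij}\delta_{kl}=\delta_{kl}\delta_{ij}\rangle.$$

**Theorem A.** *For every $n$, the group $PV_n$ is residually torsion-free nilpotent.*

**Theorem B.** *For every $n$, the group $VB_n$ has a faithful finite-dimensional real representation.*

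**Corollary C.**

1. *$VB_n$ is residually finite. It is residually nilpotent if and only if $n\le2$, and residually soluble if and only if $n\le4$.*
2. *$PV_n$ is bi-orderable, and is residually $p$-finite for every prime $p$.*
3. *The elements of $PV_n$ are separated by finite type invariants, that is, by linear forms on $\mathbb Q[PV_n]$ vanishing on a power of the augmentation ideal.*

*Proof.* Part 2 holds for every finitely generated residually torsion-free nilpotent group. The positive statements in part 1 follow by applying Gruenberg's extension theorem [Gru] to $PV_n\rtimes\mathfrak S_n$. The negative ones hold because $\mathfrak S_n\subset VB_n$. For part 3, use the matrix coefficients of the unipotent representations in Section 2. ∎

**Previous results.** Bardakov, Mikhailov, Vershinin and Wu [BMVW] proved Theorem A for $n=3$. The general statement appears as a conjecture, open for $n\geq4$, in the introduction of [DPS]. The rational graded algebra associated with $PV_n$ is known [BEER, Lee], but it does not determine the intersection of the lower central series.

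Linearity of $VB_n$ is recorded as open by Bellingeri and Paris [BelP]. To my knowledge even residual finiteness was unknown for $n\ge4$. The word problem was solved in [GoP, Ch]. Ocampo [Oc] recently proved linearity for certain virtually right-angled groups that surject onto $VB_n$, but linearity does not pass to quotients.

**Methods.** The two proofs are independent.

For Theorem A (Sections 2–3), we let $PV_n$ act unipotently using a connected graded Hopf algebra. We prove faithfulness by developing a Magnus expansion for Chterental's normal forms. The link between these normal forms and the Drinfeld double is discussed by Bar-Natan, Dancso and van der Veen [BDV]. The Hopf algebra, and the idea of Lemma 4, appear in work of Grinberg [Gri].

For Theorem B (Sections 4–6), we prove a linearity criterion for Artin groups. It bends a given representation along the hyperplanes of the cube complex of Godelle and Paris [GoP]. The use of reflections in hyperplanes is inspired by Tits' representation and by Haglund and Wise [HW]. We verify the criterion using the Bigelow–Krammer theorem and auxiliary strands.

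## 2. A unipotent action of $PV_n$

### 2.1 The action

Let $H$ be the free associative $\mathbb Q$-algebra on letters $u_{ab}$, for integers $0\le a<b$. Put

$$u_{aa}=1,\qquad \deg u_{ab}=b-a,\qquad \Delta u_{ab}=\sum_{a\le c\le b}u_{ac}\otimes u_{cb}.$$

This is a connected graded bialgebra, so it has a bijective antipode $S$. Let $\varepsilon$ be the counit, also viewed as a map $H\to H$. We use Sweedler notation $\Delta h=h_1\otimes h_2$.

Make $M=H\otimes H$ a left $H$-module by $h(a\otimes x)=ha\otimes x$, and a right $H$-comodule by

$$\nabla(a\otimes x)=(a_2\otimes x_1)\otimes a_3x_2S^{-1}(a_1).$$

Writing $\nabla m=m_0\otimes m_1$, we have the Yetter–Drinfeld identity

$$\nabla(hm)=h_2m_0\otimes h_3m_1S^{-1}(h_1).\tag{1}$$

Define $R(m\otimes m')=m_0\otimes m_1m'$. Its inverse is $m\otimes m'\mapsto m_0\otimes S(m_1)m'$. By (1), both $R_{12}R_{13}R_{23}$ and $R_{23}R_{13}R_{12}$ send

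$$m\otimes m'\otimes m''\longmapsto m_0\otimes m_1m'_0\otimes m_2m'_1m''.$$

So $\lambda_{ij}\mapsto R_{ij}$ defines a degree-preserving action of $PV_n$ on $M^{\otimes n}$. We take it to be a right action, so the first letter of a word acts first.

**Lemma 1.** *On each homogeneous component of $M^{\otimes n}$, the image of $PV_n$ is unipotent, and hence torsion-free nilpotent.*

*Proof.* Define the *weight* of a monomial $a\in H$, and of an element $a\otimes x\in M$, to be the number of letters in $a$. Add weights over tensor factors.

We claim that $\nabla m=m\otimes1$ up to terms of higher weight. This is clear for $m=1\otimes x$. For a letter $u$, we have $\Delta u\equiv u\otimes1+1\otimes u$ and $S^{-1}u\equiv-u$ modulo weight at least $2$. So if the claim holds for $m$, then (1) gives $\nabla(um)\equiv um\otimes1+m\otimes(u-u)$ modulo higher weight. The claim follows by induction.

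Thus $R_{ij}-1$ strictly raises weight. In degree $d$ all weights lie between $0$ and $d$. So $PV_n$ acts trivially on the quotients of a finite filtration of this rational vector space. ∎

It remains to prove that the action is faithful.

### 2.2 Diagrams and glides

A *labelled diagram* consists of $n$ oriented strands and finitely many arrows with distinct endpoints on the strands. Each arrow has a label $k\in\mathbb Z$. It represents a crossing of sign $(-1)^k$, with the tail on the over-strand and the head on the under-strand.

A word in the $\lambda_{ij}^{\pm1}$ gives a labelled diagram. Each letter is an arrow from strand $i$ to strand $j$, labelled $0$ for $\lambda_{ij}$ and $1$ for $\lambda_{ij}^{-1}$.

We use only *acyclic* diagrams. This means that the endpoints can be listed compatibly with the orientations, with each tail before its head. Such a diagram defines an operator on $M^{\otimes n}$ by running through the list:

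- At a tail, apply $\nabla$ to that strand and store the new factor $h\in H$.
- At the corresponding head, act on that strand by $S^k(h)$, where $k$ is the label.

Operations on different tensor factors commute, so the choice of list is irrelevant. For a word we recover the action above.

Suppose that the head of an arrow $p$, labelled $k$, is immediately followed by the tail of an arrow $r$, labelled $l$. A *glide* interchanges these two endpoints and adds two arrows.

- The first has label $k+l$. Its tail is just before that of $p$ if $k$ is even, and just after it if $k$ is odd. Its head is just after that of $r$ if $l$ is even, and just before it if $l$ is odd.
- The second has label $k+l-1$. Its tail is on the other side of the tail of $p$, and its head is on the other side of the head of $r$.

If we retain only signs, this is the glide move of [BDV]: the over-strand of $p$ is slid forward over the crossing $r$. The new diagram is acyclic, as one sees from a list in which the two interchanged endpoints are consecutive.

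*A glide does not change the operator.* Indeed, apply (1) with $h=S^k(h')$, where $h'$ is the factor stored by $p$. The first new arrow accounts for $h_3$, and the second for $S^{-1}(h_1)$. Their positions are as stated because three consecutive coactions store $h'_3,h'_2,h'_1$ in that order, and odd powers of $S$ reverse both products and coproducts.

A diagram is *OU* (over then under) if on every strand all tails precede all heads. The diagram of a word can be made OU by glides. Inductively, append an arrow from strand $i$ to strand $j$ to an OU diagram, and glide its tail back through the heads on strand $i$. The new tails are adjacent to old tails, and the new heads lie at the end of strand $j$, so the result is OU.

A *Reidemeister 2 move* deletes two arrows of opposite signs whose tails are adjacent and whose heads are adjacent. We use the following theorem of Chterental [Ch], in the form proved in [BDV, §§3–4].

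**Theorem 2.** *Let $D$ be an OU diagram obtained by glides from a word representing $\beta\in PV_n$. The reduction of its underlying signed diagram by Reidemeister 1 and 2 moves is a complete invariant of $\beta$. In particular, if Reidemeister 2 moves remove all arrows of $D$, then $\beta=1$.*

### 2.3 Patterns

A *pattern* is a finite set with two partitions into $n$ numbered, possibly empty, totally ordered sets. We call these its *tail chains* and *head chains*, and consider patterns up to isomorphism. A labelled OU diagram is the same as a labelled pattern: the points are the arrows, and we order tails and heads *against* the orientations.

Given a pattern $P$ and a linear map $f_z:H\to H$ for each $z\in P$, define an operator $P\langle f_z\rangle$ on $H^{\otimes n}$ as follows. Distribute the $i$-th input over the $i$-th tail chain by the iterated coproduct. Apply $f_z$ at each point $z$. Then multiply along the $j$-th head chain to get the $j$-th output. Empty chains give counits and units.

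For a pattern $D$ with labels $k(z)$, put

$$Z(D)=D\langle S^{k(z)}\rangle.$$

This is the operator of Section 2.2, precomposed with $x\mapsto1\otimes x$ and postcomposed with $\mathrm{id}\otimes\varepsilon$ on every strand.

A pattern with one tail chain and one head chain is a *permutation*. Let $1$ be the empty permutation, $\bullet$ the one-point permutation, and $[k]$ a point labelled $k$.

Permutations have two associative products, both with unit $1$. In $P\oplus Q$, the set $P$ precedes $Q$ in both orders. In $P\ominus Q$, it precedes $Q$ in the tail order and follows $Q$ in the head order. Write $*_k$ for $\oplus$ when $k$ is even, and for $\ominus$ when $k$ is odd.

The corresponding products of maps $H\to H$ are $(f\oplus g)(h)=f(h_1)g(h_2)$ and $(f\ominus g)(h)=g(h_2)f(h_1)$. Applying $S^k$ to the antipode axioms gives

$$S^k*_kS^{k+1}=S^{k+1}*_kS^k=\varepsilon.\tag{2}$$

A *block* of a pattern is a nonempty subset that is an interval in one tail chain and an interval in one head chain. Two points forming a block are *twins*. Twins *cancel* if they form $[k]*_k[k+1]$ or $[k+1]*_k[k]$. Deleting cancelling twins preserves $Z$ by (2), and it is a Reidemeister 2 move. A labelled pattern is *reduced* if it has no cancelling twins.

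**Proposition 3.** *If $D$ is a nonempty reduced labelled pattern, then $Z(D)\ne Z(\varnothing)$.*

*Proof of Theorem A, assuming Proposition 3.* Let $\beta\ne1$. Glide a word for $\beta$ into OU form, and delete cancelling twins until a reduced pattern $D$ remains. By Theorem 2, $D$ is nonempty. By Proposition 3, $\beta$ acts nontrivially on $M^{\otimes n}$, hence on some homogeneous component. Lemma 1 finishes the proof. ∎

## 3. A Magnus expansion for patterns

We prove Proposition 3. Adding $2$ to every label preserves reducedness and composes $Z(D)$ with the automorphism $(S^2)^{\otimes n}$. So we may assume throughout that **all labels are nonnegative**.

### 3.1 The expansion

A *series* is a possibly infinite rational combination of patterns. Let each pattern $P$ act on $H^{\otimes n}$ by $P\langle\mathrm{id}-\varepsilon\rangle$. This operator kills inputs of degree less than $|P|$, so every series acts.

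**Lemma 4.** *A nonzero series acts by a nonzero operator.*

*Proof.* Choose a pattern $P$ of minimal size in its support. Let $m_i$ be the total size of the first $i$ tail chains of $P$, with $m_0=0$. Apply the series to $\bigotimes_i u_{m_{i-1}m_i}$.

A pattern $Q$ with $|Q|\ge|P|$ gives zero unless its tail chains have the same sizes as those of $P$. In that case its points receive the distinct letters $u_{01},u_{12},\dots$ in tail order. The output is a tensor product of monomials spelling out the head chains, so it determines $Q$. Hence the contribution of $P$ cannot cancel. ∎

Given a pattern $P$ and permutations $Q_z$, let $P[Q_z]$ be the pattern obtained by replacing each point $z$ by the block $Q_z$. If $Q_z=1$, the point is deleted. Extend this operation multilinearly to series. By associativity and coassociativity, it corresponds to substituting operators into $P\langle\cdot\rangle$.

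Put $s_0=1+\bullet$, and let $s_{k+1}$ be the inverse of $s_k$ for the product $*_k$. The series $s_0$ acts as the identity, so $s_k$ acts as $S^k$ by (2). Therefore the series

$$\mathcal E(D)=D[s_{k(z)}]$$

acts as $Z(D)$. Its constant term is $1$. By Lemma 4, it suffices to find a nonempty pattern in its support.

### 3.2 Separable permutations

A permutation is *separable* if it is built from $1$ and $\bullet$ using $\oplus$ and $\ominus$. We use these elementary facts.

- Subsets of separable permutations are separable. A separable permutation with at least two points contains twins.
- For each $d$, every permutation is uniquely a $*_d$-product of nonempty $*_d$-indecomposable permutations, its *$*_d$-factors*.
- No permutation is decomposable for both products.
- Twins either lie in a single $*_d$-factor or are two consecutive one-point $*_d$-factors.

**Lemma 5.** *The series $\mathcal E(B)$, for $B$ a reduced labelled separable permutation, are linearly independent.*

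*Proof.* Put $\mathcal P_{-1}=\mathcal L_{-1}=\{1\}$. For $d\ge-1$, define:

- $\mathcal P_{d+1}$ to be the set of permutations whose $*_d$-factors lie in $\mathcal P_d\cup\{\bullet\}$;
- $\mathcal L_{d+1}$ to be the set of reduced labelled permutations whose $*_d$-factors lie in $\mathcal L_d\cup\{[d+1]\}$.

A $*_d$-decomposable member of $\mathcal L_d$ is $*_{d-1}$-indecomposable, so it lies in $\mathcal L_{d-1}$. It follows by induction that the sets $\mathcal L_d$ increase, and that members of $\mathcal L_d\setminus\mathcal L_{d-1}$ are $*_d$-indecomposable. The same holds for the $\mathcal P_d$. By induction on size, every $B$ in the statement lies in some $\mathcal L_d$.

Let $C_d$ be the space of series supported on $\mathcal P_d$. Since $C_{d+1}$ is a complete algebra under $*_d$, we have $\mathcal E(\mathcal L_d)\subset C_d$ by induction. It suffices to prove, for all $d\ge0$:

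> $(H_d)$ The series $\mathcal E(B)$, for $B\in\mathcal L_d\setminus\mathcal L_{d-1}$, are linearly independent modulo $C_{d-1}$.

For $d=0$ these series are the positive $\ominus$-powers of $1+\bullet$, so $(H_0)$ holds. Assume $(H_0),\dots,(H_d)$. For the rest of the proof all products are $*_d$, which equals $*_{d-2}$.

*The target.* Let $\mathcal X$ be the set of indecomposable members of $\mathcal P_{d-1}$, and let $\mathcal Y=\mathcal P_d\setminus\mathcal P_{d-1}$. Unique factorisation identifies our spaces with spaces of noncommutative power series:

$$C_{d+1}=\mathbb Q\langle\!\langle\mathcal X\sqcup\mathcal Y\rangle\!\rangle,\qquad C_{d-1}=\mathbb Q\langle\!\langle\mathcal X\rangle\!\rangle,\qquad C_d=C_{d-1}+U.$$

Here $U$ is the space of possibly infinite linear combinations of the letters in $\mathcal Y$, and the last sum is direct.

*The source.* Under multiplication followed by cancellation, $\mathcal L_{d+1}$ is a monoid, and $\mathcal E$ is multiplicative on it. The only cancellations are between adjacent factors $[k]$ and $[k+1]$ with $k\equiv d\pmod 2$. Hence $\mathcal L_{d+1}$ is the free product of three monoids:

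- the monoid $\mathcal L_{d-1}$;
- the infinite cyclic group generated by $[d]$, whose inverse is $[d+1]$;
- the free monoid on the other members of $\mathcal L_d\setminus\mathcal L_{d-1}$.

*The inductive step.* Let $f\in\mathbb Q\mathcal L_{d+1}$ satisfy $\mathcal E(f)\in C_d$. We must show that $f\in\mathbb Q\mathcal L_d$.

Choose distinct $B_1=[d],B_2,\dots,B_r$ in $\mathcal L_d\setminus\mathcal L_{d-1}$ so that $f$ lies in the free product of the algebras

$$\mathbb Q\mathcal L_{d-1},\quad\mathbb Q[B_1^{\pm1}],\quad\mathbb Q[B_2],\ \dots,\ \mathbb Q[B_r].$$

Let $J_0,\dots,J_r$ be their augmentation ideals. The free product is the direct sum of $\mathbb Q$ and the spaces

$$J_{i_1}\otimes\dots\otimes J_{i_m}\qquad(m\ge1,\ i_a\ne i_{a+1}).\tag{3}$$

Write $\mathcal E(B_i)=1+a_i+v_i$, where $a_i\in C_{d-1}$ has no constant term and $v_i\in U$. The $v_i$ are linearly independent by $(H_d)$. So there are linear forms $\ell_j$ on $U$, each depending on finitely many coordinates, with $\ell_j(v_i)=1$ if $i=j$ and $0$ otherwise. Define a substitution homomorphism

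$$\theta:C_{d+1}\to\mathbb Q\langle\!\langle\mathcal X,t_1,\dots,t_r\rangle\!\rangle$$

that fixes $\mathcal X$ and sends $y\in\mathcal Y$ to $\sum_j\ell_j(y)(t_j-a_j)$. It is well defined because these images have no constant term and almost all vanish. By construction,

$$\theta\mathcal E(B_i)=1+t_i,\qquad\theta(C_d)\subset C_{d-1}+\sum_j\mathbb Qt_j.\tag{4}$$

By the inductive hypothesis, $\theta\mathcal E$ embeds $J_0$ into the series in $\mathcal X$ without constant term. For $i\geq1$, it embeds $J_i$ into $t_i\mathbb Q[[t_i]]$. A word splits uniquely into maximal runs from the alphabets $\mathcal X,\{t_1\},\dots,\{t_r\}$. So $\theta\mathcal E$ is injective on each space (3), and the images of different such spaces have disjoint supports.

Now (4) forces every component of $f$ with $m\ge2$ to vanish. It also forces the component in $J_i$, for $i\geq1$, to be a multiple of $B_i-1$. Thus $f\in\mathbb Q\mathcal L_d$, which proves $(H_{d+1})$. ∎

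### 3.3 Proof of Proposition 3

By repeatedly merging twins, write $D=\bar D[B_z]$, where $\bar D$ has no twins and each $B_z$ is a nonempty labelled separable permutation. Each $B_z$ is reduced, and $\mathcal E(D)=\bar D[\mathcal E(B_z)]$.

The series $\mathcal E(B_z)$ is supported on separable permutations. By Lemma 5 it contains some nonempty $P_z$ with coefficient $c_z\ne0$. We claim that $P=\bar D[P_z]$ has coefficient $\prod_z c_z$ in $\mathcal E(D)$.

Suppose that $P=\bar D[Q_z]$, with each $Q_z$ separable and possibly empty. If $Q_z$ is nonempty, the points $y$ for which $P_y$ meets $Q_z$ form a block of $\bar D$. This block is isomorphic to a subset of $Q_z$, so it is separable. Since $\bar D$ has no twins, it is a single point.

Thus each $Q_z$ lies inside a single $P_y$. There are $|\bar D|$ sets $Q_z$, and they cover the $|\bar D|$ nonempty sets $P_y$. So the two partitions coincide, and the tail orders give $Q_z=P_z$ for all $z$. This proves the claim, Proposition 3 and Theorem A. ∎

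## 4. A linearity criterion for Artin groups

Let $A$ be an Artin group with finite standard generating set $\mathcal S$ and Coxeter matrix $(m_{ef})$. For $X\subset\mathcal S$, let $A_X$ be the subgroup generated by $X$. Call $X$ a *clique* if $m_{ef}<\infty$ for all $e,f\in X$. The empty set is a clique. We write $X-e$ and $X+e$ for removing and adding an element.

**Proposition 6.** *Suppose there are a representation $\rho:A\to GL_d(\mathbb R)$ and matrices $Y_e\in GL_d(\mathbb R)$, for $e\in\mathcal S$, with the following properties.*

*(a) If $f\ne e$, then $Y_e$ commutes with $Y_f$ and with $\rho(f)$.*

*(b) Let $X$ be a clique, let $e,f\in X$ (possibly equal), and let $g\in A_X$. If $\langle Y_e,\rho(g)Y_f\rho(g)^{-1}\rangle$ is soluble, then $g\in A_{X-e}A_{X-f}$.*

*Then $A$ has a faithful finite-dimensional real representation.*

*Proof.* **Step 1: a nonnegative invariant.** For real $d\times d$ matrices $Y,Y'$, put

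$$F(Y,Y')=\sum_w\Big(\operatorname{tr}\big((YY'-Y'Y)\,w(Y,Y')\big)\Big)^2,$$

where $w$ runs over the positive words of length at most $d^2$, including the empty word. The polynomial $F$ is symmetric, nonnegative and invariant under simultaneous conjugation. It vanishes on commuting pairs.

Suppose that $Y,Y'$ are invertible and $F(Y,Y')=0$. The words $w$ span the algebra generated by $Y$ and $Y'$. So the ideal generated by $YY'-Y'Y$ in this algebra consists of matrices of trace zero. Such an ideal is nilpotent, and the quotient is commutative. Hence $\langle Y,Y'\rangle$ is soluble.

**Step 2: bending.** Let $\Omega=\mathcal S\times M_d(\mathbb R)$, with $A$ acting on the second coordinate by conjugation through $\rho$. Call the first coordinate the *type*. Put $\omega_e=(e,Y_e)$. By (a), it is fixed by $A_{\mathcal S-e}$.

Choose $T\in\mathbb R$ transcendental over the field generated by the entries of all $\rho(e)$ and $Y_e$. For $\omega=(e,Y)$ and $\omega'=(f,Y')$, set

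$$G(\omega,\omega')=F(Y,Y')+\chi(m_{ef}=\infty),\qquad B(\omega,\omega')=\chi(e=f)-T\,G(\omega,\omega'),$$

where $\chi$ is $1$ if the condition holds and $0$ otherwise. Adjoin an $A$-fixed point $o$ to $\Omega$, and put $B(\omega,o)=1$.

Let $\mathcal V$ be the space of real functions on $\Omega\sqcup\{o\}$ that are polynomials of degree at most $2d^2+4$ on each $\{e\}\times M_d(\mathbb R)$. It is finite-dimensional, and it contains the constant function $\mathbf 1$ and every $B(\omega,\cdot)$. Write $\hat g$ for the natural action of $g\in A$ on $\mathcal V$. For $\omega\in\Omega$, define

$$r_\omega\phi=\phi-2\phi(\omega)B(\omega,\cdot).$$

Since $B(\omega,\omega)=1$, each $r_\omega$ is an involution. Also $\hat gr_\omega\hat g^{-1}=r_{g\omega}$, and $r_\omega$ commutes with $r_{\omega'}$ when $B(\omega,\omega')=0$.

Write $r_e=r_{\omega_e}$. For a clique $X$, the $r_e$ with $e\in X$ commute. Let $r_X$ be their product. Since $r_f$ commutes with $\hat e$ for $f\ne e$, we have $r_e\hat er_e=r_X\hat er_X$ for $e\in X$. Every defining relation of $A$ involves only a clique. Therefore

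$$\rho'(e)=r_e\hat er_e$$

defines a representation of $A$, and $\rho'(g)=r_X\hat gr_X$ for $g\in A_X$. We show that $\rho'$ is faithful.

**Step 3: a graph.** Consider the graph whose vertices are the cosets $gA_X$, each recorded together with its clique $X$. Whenever $e\notin X$ and $X+e$ is a clique, join $gA_X$ to $gA_{X+e}$ by an edge *labelled* $g\omega_e$. The label is well defined, and the graph is connected.

The operator $\rho'(g)r_X\hat g^{-1}$ depends only on the vertex $gA_X$. Crossing an edge labelled $\omega$ multiplies it on the right by $r_\omega$. So if a path from $A_\varnothing$ to $gA_\varnothing$ has labels $\eta_1,\dots,\eta_L$, then

$$\rho'(g)\hat g^{-1}=r_{\eta_1}\cdots r_{\eta_L}.\tag{5}$$

*Claim 1. Suppose that consecutive edges of a path have labels $\eta,\eta'$ with $G(\eta,\eta')=0$. If their types agree, the path backtracks there. Otherwise they can be replaced by a two-edge path with the same ends and labels $\eta',\eta$.*

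Translate so that the middle vertex is $A_X$. Up to reversing the path there are three cases, in which $a,a'\in A_X$.

- The ends are $A_{X+e}$ and $A_{X+f}$. If $e=f$, the path backtracks. Otherwise $G=0$ gives $m_{ef}<\infty$, and we pass through $A_{X+e+f}$.
- The ends are $aA_{X-e}$ and $A_{X+f}$. Then $e\ne f$, and we pass through $aA_{X-e+f}$. The labels are as claimed because $a\omega_f=\omega_f$.
- The ends are $aA_{X-e}$ and $a'A_{X-f}$. By Step 1 and (b), $a^{-1}a'\in A_{X-e}A_{X-f}$. So we may choose the representatives with $a=a'$. If $e=f$, the path backtracks. Otherwise we pass through $aA_{X-e-f}$.

This proves Claim 1.

Now let $g\ne1$, and take a shortest path in (5), so that $L\ge1$. A *chain of length $k\ge0$* is a sequence $i_0<\dots<i_k$ with $G(\eta_{i_{a-1}},\eta_{i_a})>0$ for $1\le a\le k$.

*Claim 2. If $i<j$ and $\eta_i,\eta_j$ have the same type, then some chain runs from $i$ to $j$.*

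Let $J$ be the set of indices in $[i,j]$ reached by chains starting at $i$. Suppose that $j\notin J$. If $a\in J$, $b\in[i,j]\setminus J$ and $a<b$, then $G(\eta_a,\eta_b)=0$. By Claim 1, we can move the labels indexed by $[i,j]\setminus J$ to the left of those indexed by $J$, one adjacent interchange at a time. The path remains shortest, so it never backtracks. But at some stage $\eta_j$ immediately follows $\eta_i$, and Claim 1 then gives a backtrack. This contradiction proves Claim 2.

**Step 4: no cancellation.** The function $\mathbf 1$ is fixed by $\hat g$. Expanding (5) gives

$$(\rho'(g)\mathbf 1)(o)-1=\sum_{k\ge0}\ \sum_{i_0<\dots<i_k}(-2)^{k+1}\prod_{a=1}^kB(\eta_{i_{a-1}},\eta_{i_a}).$$

Expand each factor as $\chi-TG$, and regard the sum as a polynomial in $T$. Let $m$ be the maximal length of a chain.

Consider a nonzero term that uses some factor $\chi$. By Claim 2, each such step can be replaced by a chain of positive length. The result is a chain whose length exceeds the degree of the term. So this term has degree less than $m$.

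The remaining nonzero terms correspond to chains. Hence the coefficient of $T^m$ is

$$-2^{m+1}\sum_{\text{chains of length }m}\ \prod_{a=1}^mG(\eta_{i_{a-1}},\eta_{i_a})<0.$$

The polynomial is nonzero, and $T$ is transcendental over its coefficients. Thus $\rho'(g)\ne1$. ∎

## 5. A representation faithful on paths and cycles

For a finite set $I$, let $KB_I$ be the group $KB_{|I|}$ with indices in $I$. View the generator $\delta_{ij}$ as a directed edge from $i$ to $j$. A clique is then a vertex-disjoint union of directed paths and of directed cycles of length at least $3$.

By van der Lek's theorem [vdL], each subgroup $A_X$ is the Artin group on $X$. So a path on $k$ vertices generates the braid group $B_k$, and a $k$-cycle generates the affine Artin group of type $\widetilde A_{k-1}$. We use two published results.

**Annular braids** [KP]. Let $\sigma_0,\dots,\sigma_{k-1}$ be the standard generators of $B_{k+1}$, where $k\geq3$, and put $\zeta=\sigma_0^2\sigma_1\cdots\sigma_{k-1}$. The Artin group of type $\widetilde A_{k-1}$ embeds in $B_{k+1}$ by sending its generators to

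$$\sigma_1,\ \dots,\ \sigma_{k-1},\ \zeta\sigma_{k-1}\zeta^{-1}.$$

Geometrically, it embeds in the mapping class group of an annulus with $k$ marked points on the core circle. Its generators act as the half twists between consecutive points.

**The Lawrence–Krammer–Bigelow representation** [JK, §§1–3]. Let $q,s$ be algebraically independent real numbers. Let $V$ be the real vector space with basis $v_0,v_1,\dots$, where $\deg v_j=j$. Put $Kv_j=sq^{-2j}v_j$ and $Ev_j=v_{j-1}$, with $v_{-1}=0$. On a tensor power of $V$, put

$$\mathbf E=\sum 1\otimes\dots\otimes1\otimes E\otimes K\otimes\dots\otimes K,$$

summed over the position of $E$. There is an invertible operator $\mathsf R$ on $V\otimes V$ of the form

$$\mathsf R(v_a\otimes v_b)=\sum_{m=0}^a c_{abm}\,v_{b+m}\otimes v_{a-m},\qquad c_{abm}\in\mathbb Q(q,s),\quad c_{a00}=s^{-a}.\tag{6}$$

It satisfies the braid relation, and the resulting action of $B_k$ on $V^{\otimes k}$ commutes with $\mathbf E$. Let $W_k$ be the kernel of $\mathbf E$ in degree $2$. Jackson and Kerler identify $W_k$ with the Lawrence–Krammer–Bigelow representation, up to an automorphism of $B_k$. So $B_k$ acts faithfully on $W_k$ by [Big, Kra].

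**Lemma 7.** *The group $KB_I$ has a finite-dimensional real representation $\psi$ that is faithful on $A_C$ for every directed path $C$ and every directed cycle $C$ of length at least $3$.*

*Proof.* Let $\Theta_i(z)$ act on the $i$-th tensor factor by $v_j\mapsto z^jv_j$. Choose $u\in\mathbb R$ transcendental over $\mathbb Q(q,s)$. On the degree $2$ part of $V^{\otimes I}$, put

$$\mathsf R_{ij}(z)=\Theta_j(z)\mathsf R_{ij}\Theta_j(z)^{-1},\qquad\psi(\delta_{ij})=\mathsf R_{ij}(u).$$

Since $\mathsf R$ preserves degree, conjugation by $\prod_i\Theta_i(z_i)$ changes $\mathsf R_{ij}(u)$ to $\mathsf R_{ij}(uz_j/z_i)$. Along a path we can therefore make all the parameters equal to $1$. This proves the braid relations, and the commutation relations are clear. It also proves faithfulness on paths, by placing $v_0$ in every factor off the path.

For a cycle with vertices $1,\dots,k$, the same procedure gives the operators

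$$\mathsf R_{12},\ \dots,\ \mathsf R_{k-1,k},\ \mathsf R_{k1}(z)\tag{7}$$

on the degree $2$ part of $V^{\otimes k}$, with $z=u^k$. The entries of any word in these operators and their inverses lie in $\mathbb Q(q,s)[z^{\pm1}]$. Since $u^k$ is transcendental, it suffices to prove that (7) is faithful for one nonzero value of $z$.

Number the factors of $V^{\otimes(k+1)}$ from $0$ to $k$, with $\sigma_i$ acting on factors $i$ and $i+1$. Put $W=W_{k+1}$. Let $p_i:V^{\otimes(k+1)}\to V^{\otimes k}$ take the coefficient of $v_0$ in factor $i$, and renumber the other factors from $1$ to $k$.

The map $p_0$ is injective on $W$. Indeed, if $\sum_j v_j\otimes w_j\in W$, then $K^{\otimes k}w_{j+1}=-\mathbf Ew_j$, so $w_0$ determines every $w_j$.

By (6), we have $p_i\sigma_i=\Theta_{i+1}(s^{-1})p_{i+1}$. So $\gamma=\sigma_0\cdots\sigma_{k-1}$ satisfies $p_0\gamma=s^{-2}p_k$ in degree $2$.

Put $\kappa=q^2s^{-k-1}$, and define

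$$c(v_{j_0}\otimes\dots\otimes v_{j_k})=\kappa^{j_k}\,v_{j_k}\otimes v_{j_0}\otimes\dots\otimes v_{j_{k-1}}.$$

In degree $2$ we have $K_0\mathbf Ec=c\mathbf E$, where $K_0$ is $K$ acting on factor $0$. To check this, compare the terms in which $j_i$ is lowered.

- For $i<k$, both coefficients are $\kappa^{j_k}\prod_{l>i}sq^{-2j_l}$.
- For $i=k$, they are $\kappa^{j_k}s^{k+1}q^{-2}$ and $\kappa^{j_k-1}$, which are equal.

Hence $c$ preserves $W$. Since $p_0c=p_k$ and $p_0$ is injective on $W$, we get $\gamma=s^{-2}c$ on $W$.

Let $\tau$ be the cyclic shift of $V^{\otimes k}$ that moves the last factor to the front. On $W$,

$$p_0\zeta=p_0\sigma_0\gamma=s^{-2}\Theta_1(s^{-1})p_1c=s^{-2}\Theta_1(\kappa/s)\,\tau\,p_0.$$

So $p_0|_W$ intertwines $\sigma_1,\dots,\sigma_{k-1},\zeta\sigma_{k-1}\zeta^{-1}$ with the operators (7) for $z=\kappa/s$. The former give a faithful action of the affine Artin group on $W$. Since $p_0|_W$ is injective, (7) is faithful. ∎

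## 6. Proof of Theorem B

We apply Proposition 6 to $A=KB_n$. Subdivide each directed edge $e=\delta_{ij}$ using two new vertices:

$$i\to a_e\to b_e\to j.$$

Let $I$ consist of $1,\dots,n$ and all the new vertices. Let $x_e,y_e,z_e\in KB_I$ be these three edges, in order. Define

$$\Phi(e)=x_ey_e^{-1}z_ey_ex_e^{-1}.$$

For a path or cycle $C$, let $C'$ denote its subdivision.

### 6.1 A geometric model

Let $C$ have vertices $1,\dots,k$ in order. Put $\Sigma_0=[0,k+1]\times[-1,1]$ if $C$ is a path, and $\Sigma_0=(\mathbb R/k\mathbb Z)\times[-1,1]$ if $C$ is a cycle. Mark the vertex $i$ at the point $(i,0)$. Then $A_C$ embeds in the mapping class group of $\Sigma_0$, with boundary fixed pointwise, by clockwise half twists along the horizontal segments.

For the edge $e$ from $i$ to $i+1$, let

$$N_e=\{i+\tfrac12\}\times[-1,1].$$

Cutting along $N_e$ leaves one or two discs. So $A_{C-e}$ consists exactly of the mapping classes that preserve the isotopy class of $N_e$.

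Attach an outer collar to $\Sigma_0$ to obtain a surface $\Sigma$. Mark also the top of $N_e$ as $a_e$ and its bottom as $b_e$. Straight segments draw $C'$ as an embedded zigzag, and $A_{C'}$ embeds in the mapping class group of $\Sigma$ by clockwise half twists.

The half twist $y_e^{-1}$ carries the segment $[b_e,i+1]$ to $[a_e,i+1]$, up to isotopy. Then $x_e$ carries this to $[i,i+1]$. Thus $\Phi(e)$ is the half twist along the horizontal segment.

Taking $C$ to be a path with two edges shows that $\Phi$ respects the braid relations. It respects the commutation relations because disjoint edges have disjoint subdivisions. So $\Phi:KB_n\to KB_I$ is a homomorphism. For $g\in A_C$, the mapping class $\Phi(g)$ is $g$ extended by the identity over the collar.

**Lemma 8.** *Let $C$ be a directed path, or a directed cycle of length at least $3$. Let $e,f\in C$ and $g\in A_C$. If $\langle y_e,\Phi(g)y_f\Phi(g)^{-1}\rangle$ is soluble, then $g\in A_{C-e}A_{C-f}$.*

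*Proof.* The two generators are the half twists along $N_e$ and $gN_f$. Their squares are the Dehn twists about the boundaries of disc neighbourhoods of these arcs. These curves are separating, so their geometric intersection number is even. If it were at least $2$, the twists would generate a free group of rank $2$ [FM, Theorem 3.14]. So the curves can be made disjoint.

If $e\ne f$, the two discs contain different pairs of marked points, so they are then disjoint. If $e=f$, they are nested and contain the same pair, so the arcs are isotopic. In either case the arcs can be made to have disjoint interiors in $\Sigma$.

The same holds in $\Sigma_0$. By the bigon criterion for arcs [FM, §1.2], excess intersections give a bigon or half-bigon in $\Sigma$ with no marked points in its interior. Its boundary lies in $\Sigma_0$. Every point outside $\Sigma_0$ can be joined to $\partial\Sigma$ without meeting $\Sigma_0$, so the whole bigon lies in $\Sigma_0$ and can be removed there. We may therefore assume that $N_e$ and $gN_f$ have disjoint interiors.

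If $e=f$, the two arcs now bound a disc with no marked points in its interior. This disc also lies in $\Sigma_0$. Hence $g\in A_{C-e}$.

Suppose that $e\ne f$. After cutting along $N_e$, the arcs $N_f$ and $gN_f$ lie in the same disc and have the same endpoints. We check that they have equally many marked points on their left.

Choose a homomorphism $\varphi:H_1(\Sigma_0\setminus\{1,\dots,k\})\to\mathbb Z$ taking the value $1$ on each small positive loop around a marked point. A half twist changes an arc with endpoints on the boundary by a multiple of the difference of two such loops in homology. Since $g$ is a product of half twists and their inverses, $\varphi(gN_f-N_f)=0$. Up to sign, this number is the difference of the two counts.

Hence some homeomorphism of the cut disc, fixing its boundary and preserving its marked set, carries $N_f$ to $gN_f$. It defines an element $h\in A_{C-e}$. Then $h^{-1}g$ preserves $N_f$, so $h^{-1}g\in A_{C-f}$. ∎

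### 6.2 Verification of the criterion

Take $\psi$ from Lemma 7, and put

$$\rho=\psi\circ\Phi,\qquad Y_e=\psi(y_e).$$

If $f\ne e$, the edge $y_e$ is disjoint from $x_f$, $y_f$ and $z_f$. This gives condition (a) of Proposition 6.

For condition (b), let $X$ be a clique. The group $A_X$ is the direct product of the groups of its components. If $e$ and $f$ lie in different components, then $A_X=A_{X-e}A_{X-f}$, and there is nothing to prove.

Suppose that $e$ and $f$ lie in one component $C$, and that $\langle Y_e,\rho(g)Y_f\rho(g)^{-1}\rangle$ is soluble. Write $g=g_Cg'$, with $g_C\in A_C$ and $g'\in A_{X\setminus C}$. Since $\Phi(g')$ commutes with $y_f$, this soluble group is the image under $\psi$ of

$$\langle y_e,\Phi(g_C)y_f\Phi(g_C)^{-1}\rangle\subset A_{C'}.$$

By Lemma 7, $\psi$ is faithful on $A_{C'}$. Lemma 8 therefore gives $g_C\in A_{C-e}A_{C-f}$, and so $g\in A_{X-e}A_{X-f}$.

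By Proposition 6, $KB_n$ has a faithful finite-dimensional real representation. It has index $n!$ in $VB_n$, so the induced representation of $VB_n$ is finite-dimensional and faithful. This proves Theorem B. ∎
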